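\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\R}{\mathcal R}
\newcommand{\T}{\mathcal T}
\newcommand{\X}{\mathcal X}
\newcommand{\sst}{\mathrm{ss}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\cok}{cok}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\rank}{rank}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

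\begin{document}
\title[Cokernels of noncommutative polynomials]{Cokernels of noncommutative polynomials\\ in random matrices via Hall numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the cokernel of any noncommutative polynomial in independent random integer matrices obeys a universal limit law at finitely many primes, and we compute that law. Since the rows of such a matrix are dependent, we pass to finitely presented modules over the free algebra, where the moments are given by the Euler form and are inverted by Hall numbers. It follows that every nonzero polynomial in independent Bernoulli matrices is nonsingular with probability tending to one.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a random $N\times N$ integer matrix and let $p$ be a prime. The {\em cokernel} of $X$ is the abelian group $\cok X=\ZZ^N/X\ZZ^N$, and the {\em Cohen--Lenstra measure} \cite{CL} gives a finite abelian $p$-group $B$ the mass $|\Aut B|^{-1}\prod_{j\ge1}(1-p^{-j})$. E. Friedman and L. Washington \cite{FW} obtained this measure as the limit law of the cokernel of a Haar random $p$-adic matrix. M. Wood \cite{Wo} showed that the limit is {\em universal}: it is the limit law of $\cok X\otimes\ZZ_p$ whenever the entries are independent and not too concentrated modulo $p$.

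Over the complex numbers, the theory of one matrix extends to all noncommutative polynomials in independent matrices, through D. Voiculescu's asymptotic freeness \cite{Vo}. For cokernels, two families of polynomials have been understood. Polynomials in a single Haar matrix were studied by G. Cheong with Y. Huang \cite{CH} and with N. Kaplan \cite{CK}, and by J. Lee \cite{Le}; universality in one variable was proved by Cheong and M. Yu \cite{CY}. The products $X_1\cdots X_k$ were treated by H. Nguyen and R. Van Peski \cite{NV}. In a related direction, D. Ernst-West, D. Puder and M. Seidel \cite{EPS} computed limiting moments of the kernel of $w-1$, for a word $w$ in uniformly random invertible matrices over a finite field.

These works leave the general case open. We know of no universality theorem even for the commutator $X_1X_2-X_2X_1$.
\begin{quote}
{\em Does $\cok f(X_1,\dots,X_r)$ have a universal limit law for every noncommutative polynomial $f$, and how is the law read off from $f$?}
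\end{quote}
The difficulty is that the rows of $f(X_1,\dots,X_r)$ are dependent. In one variable the cokernel is a module over $\ZZ[x]/(f)$, which makes up for this. In several variables the corresponding object $R/Rf$, with $R$ the free algebra, is only a module, and it has infinite rank.

We answer the question by an idea of J. Axtell and K.-H. Lee \cite{AL}. They extended Bridgeland's Hall algebra \cite{Br} to quivers with loops, whose projectives are infinite dimensional. Their method is to work with finitely presented modules and two-term complexes, and to let the Euler form against finite modules measure what cannot be counted. Here the quiver has one vertex and $r$ loops, and the finite module $V$ is the one defined by the random matrices. We show that $|\Hom(M,V)|$ has expectation close to $\sum_U e^{\langle M/U,V\rangle}$, the sum being over the finitely many submodules $U$ that maximize the Euler form (Theorem \ref{thm:moment}). The modules that are semistable for this form make up an abelian category with finite Hall numbers, and each of them determines a finite ring $\Lambda$. The general limit theorem (Theorem \ref{thm:limit}) says that, seen from this category, $V$ converges to a random $\Lambda$-module $\X$ with law
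\begin{equation}\label{eq:mu}
\mu_\Lambda(B)=\frac1{|\Aut B|}\prod_{S}\prod_{j\ge1}\Big(1-\frac{|\Ext^1_\Lambda(S,B)|}{|\Hom_\Lambda(S,B)|}\,|\End S|^{-j}\Big),
\end{equation}
where $S$ runs over the simple $\Lambda$-modules.

Section \ref{sec:cok} applies this to an arbitrary finite family of matrices over $\ZZ\langle x_1,\dots,x_r\rangle$ and contains the main result (Theorem \ref{thm:main}). For one polynomial $f$ that is nonzero modulo each prime dividing $a$, it gives convergence in distribution
\[
\cok f(X_1,\dots,X_r)\otimes\ZZ/a\ \longrightarrow\ \Hom_\Lambda(B_f,\X),
\]
where $\Lambda$ and the finite module $B_f$ depend only on $f$ and $a$. The limit at $p$ is the Cohen--Lenstra measure exactly when $f$ is irreducible modulo $p$ with no extra endomorphisms (Corollary \ref{cor:CL}). Finally, the rank of a polynomial matrix at independent discrete random matrices is exactly $N$ times its inner rank, with probability tending to one (Corollary \ref{cor:rank}). This extends J. Koml\'os's theorem \cite{Ko} to all polynomials. Free probability determines this rank only up to $o(N)$; see \cite{MSY}.

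\subsection{Assumptions}\label{ass}
Fix $r\ge1$, a real number $0<\varepsilon<1$, and a nonzero finite commutative principal ideal ring $\OO$, such as $\ZZ/a$ or $\FF_q$. For each $N$, let $X=(X_1,\dots,X_r)$ be a tuple of random $N\times N$ matrices over $\OO$ such that
\begin{itemize}
\item[(a)] the $rN^2$ entries $X_i(j,l)$ are independent,
\item[(b)] each entry lies in any given coset of a proper additive subgroup of $\OO$ with probability at most $1-\varepsilon$.
\end{itemize}
The entries need not be identically distributed. For $\OO=\ZZ/a$, condition (b) says that no residue class modulo a prime dividing $a$ has probability above $1-\varepsilon$. This is the hypothesis of \cite{Wo}. Symmetric matrices are excluded by (a), and we treat only finitely many primes at a time.

\subsection{Notation}
Let $R=\OO\langle x_1,\dots,x_r\rangle$, and let $\R$ be the category of finitely presented left $R$-modules. Let $V=\OO^N$, with $x_i$ acting by $X_i$. Unadorned $\Hom$ and $\Ext$ are over $R$. In Sections \ref{sec:fp}--\ref{sec:conv}, tensor products are over $\OO$.

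For a finite $\OO$-module $W$, put $W^*=\Hom_\OO(W,\OO)$. The ring $\OO$ is self-injective, $|W^*|=|W|$, and the submodules of $W^*$ are the $(W/K)^*$ with $K\subset W$. Implied constants, and the constants $c>0$, do not depend on $N$ or on the laws of the entries.

\section{Finitely presented modules}\label{sec:fp}

No probability is used in this section.

\subsection{Two-term complexes}

\begin{definition}
A {\em partial representation} $\Gamma=(W,D_i,\varphi_i)$ consists of a finite $\OO$-module $W$, submodules $D_1,\dots,D_r\subset W$, and $\OO$-linear maps $\varphi_i\colon D_i\to W$. We let $M(\Gamma)\in\R$ be the cokernel of the map
\begin{equation}\label{eq:complex}
\partial\colon\bigoplus_{i}R\otimes D_i\longrightarrow R\otimes W,\qquad
\partial(g\otimes d)=gx_i\otimes d-g\otimes\varphi_i(d)\quad(d\in D_i).
\end{equation}
\end{definition}

\begin{lem}\label{lem:basic}
The maps $\partial$ and $W\to M(\Gamma)$ are injective. If $m_1,\dots,m_r\in M(\Gamma)$ satisfy $\sum_i x_im_i\in W$, then $m_i\in D_i$ for all $i$.
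\end{lem}

\begin{proof}
The words $gx_i$ are distinct for distinct pairs of a word $g$ and an index $i$. Hence $\partial$ raises the degree of every nonzero element by exactly one, which gives the first claim.

For the second, lift $m_i$ to $\tilde m_i\in R\otimes W$. Then $\sum_i x_i\tilde m_i=1\otimes u+\partial\xi$ for some $u\in W$ and some $\xi$. Write $\xi=\sum_i1\otimes d_i+\sum_ix_i\xi_i$ with $d_i\in D_i$. Comparing the terms whose word begins with $x_i$ gives $\tilde m_i=1\otimes d_i+\partial\xi_i$. So $m_i=d_i$.
\end{proof}

Call an $\OO$-submodule $K\subset W$ {\em closed} if $\varphi_i(K\cap D_i)\subset K$ for all $i$. For every $R$-submodule $U\subset M(\Gamma)$, the intersection $U\cap W$ is closed. A closed $K$ gives partial representations
\[
\Gamma_K=(K,K\cap D_i,\varphi_i),\qquad \Gamma/K=(W/K,(D_i+K)/K,\varphi_i),
\]
and a short exact sequence of the complexes \eqref{eq:complex}. By Lemma \ref{lem:basic} and the snake lemma,
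\begin{equation}\label{eq:closed}
M(\Gamma_K)=RK,\qquad M(\Gamma/K)=M(\Gamma)/RK,\qquad RK\cap W=K.
\end{equation}

\begin{lem}\label{lem:exist}
Every $M\in\R$ has the form $M(\Gamma)$, and $W$ can be chosen to contain any given finite subset of $M$. Finitely generated submodules of $M$ are finitely presented, so $\R$ is an abelian category.
\end{lem}

\begin{proof}
Write $M$ as a quotient of $R^n$ by finitely many relations. Choose $d$ so that the relations, and lifts of the given elements, have degree at most $d$. Let $W\subset M$ be the image of the elements of degree at most $d$. Put $D_i=\{u\in W\mid x_iu\in W\}$ and $\varphi_i(u)=x_iu$.

There is a natural map $M(\Gamma)\to M$. Define $\tau\colon R^n\to M(\Gamma)$ by sending each basis vector to its image in $W$. By induction on the length of words, $\tau$ sends every element of degree at most $d$ to its image in $W$. So $\tau$ kills the relations and induces an inverse of the natural map.

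If $U\subset M$ is finitely generated, take $W$ to contain its generators. Then $U=M(\Gamma_{U\cap W})$ by \eqref{eq:closed}.
\end{proof}

\subsection{The Euler form}
For $M\in\R$, let $\sigma_M\colon M^r\to M$ be the map $(m_i)\mapsto\sum_ix_im_i$. Put
\[
\chi(M)=\log|\cok\sigma_M|-\log|\ker\sigma_M|,\qquad
\langle M,V\rangle=\log|\Hom(M,V)|-\log|\Ext^1(M,V)|.
\]
The second quantity is the Euler form of \cite[\S2.3]{AL}, with orders in place of dimensions.

\begin{lem}\label{lem:euler}
The number $\chi(M)$ is well defined and additive on short exact sequences. We have $\Ext^2(M,V)=0$, and
\[
\chi(M(\Gamma))=\log|W|-\sum_i\log|D_i|,\qquad \langle M,V\rangle=N\chi(M).
\]
\end{lem}

\begin{proof}
The map $\sigma_{R\otimes W}$ is injective with cokernel $W$. The claims on $\chi$ follow from the snake lemma, applied to the resolution \eqref{eq:complex} and to short exact sequences.

Since $R$ is $\OO$-free and $V$ is $\OO$-injective, $\Ext^j(R\otimes W,V)=\Ext^j_\OO(W,V)$ vanishes for $j>0$. It has order $|W|^N$ for $j=0$. Now apply $\Hom(-,V)$ to \eqref{eq:complex}.
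\end{proof}

\begin{lem}\label{lem:compare}
Let $M=M(\Gamma)$.
\begin{enumerate}[(i)]
\item Let $U\subset M$ be finitely generated, and put $K=U\cap W$. Then $\chi(U)\ge\chi(RK)$, with equality only if $U=RK$.
\item Let $K'\subset W$ and $E_i\subset D_i$ be $\OO$-submodules with $E_i+\varphi_i(E_i)\subset K'$ for all $i$. Then there is a closed $K''$ with $\log|K'|-\sum_i\log|E_i|\ge\chi(RK'')$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Passing to $\Gamma/K$, we may assume $U\cap W=0$ and $U\ne0$. We must show that $\chi(U)>0$. The map $\sigma_U$ is injective by Lemma \ref{lem:basic}, so it suffices to show that it is not surjective.

Let $W_n$ be the span of the $gW$ for words $g$ of length at most $n$. Take the least $n$ with $U\cap W_n\ne0$, so $n\ge1$, and take $u\ne0$ in this intersection. Write $u=u_0+\sum_i x_im_i'$ with $u_0\in W$ and $m_i'\in W_{n-1}$. Suppose $u=\sum_i x_im_i$ with $m_i\in U$. Then $m_i-m_i'\in D_i$ by Lemma \ref{lem:basic}. Hence $m_i\in U\cap W_{n-1}=0$, a contradiction.

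(ii) Replace $E_i$ by $E_i'=D_i\cap K'$, and $K'$ by $K'+\sum_i\varphi_i(E_i')$. The hypothesis still holds, and $|K'|$ is multiplied by at most $\prod_i|E_i'/E_i|$. So the left side does not increase. Repeat until nothing changes. Then $K'$ is closed, $E_i=D_i\cap K'$, and the left side equals $\chi(RK')$.
\end{proof}

\subsection{Semistable modules}
For $M\in\R$, let $\rho(M)$ be the maximum of $\chi(M/U)$ over the finitely generated submodules $U$. Call $U$ {\em optimal} if it attains the maximum. By Lemma \ref{lem:compare}(i), the maximum exists and every optimal submodule is $RK$ for a closed $K$. The number $\nu(M)$ of optimal submodules is therefore finite.

Since $\chi(U+U')+\chi(U\cap U')=\chi(U)+\chi(U')$, sums and intersections of optimal submodules are optimal. Let $M^-$ be the smallest one and $M^+$ the largest.

\begin{definition}
A module $T\in\R$ is {\em semistable} if $\chi(T)=\rho(T)=0$. Equivalently, $\chi(T)=0$ and $\chi(U)\ge0$ for all finitely generated $U\subset T$. Let $\T\subset\R$ be the full subcategory of semistable modules. For $M\in\R$, put $M^\sst=M^+/M^-$.
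\end{definition}

The module $M^\sst$ is semistable, because $\chi(M^+/U)=\chi(M/U)-\rho(M)$ for $U\subset M^+$. The definition is modelled on A. King's \cite{Ki}. Over a field, $\T$ is P. M. Cohn's category of torsion modules \cite{Co}.

\begin{prop}\label{prop:T}
The category $\T$ is closed under kernels, cokernels and extensions in $\R$. An object $T$ has exactly $\nu(T)$ subobjects in $\T$, and all $\Hom$ sets in $\T$ are finite.
\end{prop}

\begin{proof}
The image of a map in $\T$ has $\chi\ge0$ as a submodule and $\chi\le0$ as a quotient. So the image, kernel and cokernel have $\chi=0$. Submodules and quotients of a semistable module that have $\chi=0$ are semistable. In particular, the subobjects of $T$ are its optimal submodules.

A finitely generated submodule of an extension of $T''$ by $T'$ is an extension of a submodule of $T''$ by one of $T'$, so it has $\chi\ge0$. Finally, a map $T\to T'$ is determined by its graph, which is a subobject of $T\oplus T'$.
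\end{proof}

\subsection{The ring $\Lambda(T)$}
Fix $T\in\T$. Let $\T(T)$ be the abelian category of all subquotients, taken in $\T$, of the objects $T^m$. Its simple objects $S$ are the composition factors of $T$. Put $q_S=|\End S|$, and write $[Y:S]$ for the multiplicity of $S$ in $Y$. An object is {\em local with top} $S$ if it has a unique maximal subobject, with quotient $S$. The next argument is due to O. Gabber in the case of a base field; see \cite[\S2]{De}.

\begin{lem}\label{lem:proj}
Let $E\in\T(T)$ be local with top $S$. If $|\Hom(E,T)|\ge q_S^{[T:S]}$, then $E$ is projective in $\T(T)$ and $|\Hom(E,Y)|=q_S^{[Y:S]}$ for all $Y\in\T(T)$. Such an $E$ exists for each $S$.
\end{lem}

\begin{proof}
For all $Y$ we have $|\Hom(E,Y)|\le q_S^{[Y:S]}$, by left exactness and the case of simple $Y$. Suppose equality holds for the middle term of a short exact sequence. Then it holds for the outer terms, and $\Hom(E,-)$ preserves the sequence. Starting from the $T^m$, we obtain the first claim.

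For existence, choose a composition series $(T_j)$ of $T$. For each $j$ and each map $\alpha\colon S\to T_j/T_{j-1}$, take a copy of $T_j$. Let $E'\subset S\oplus\bigoplus_{j,\alpha}T_j$ consist of the tuples $(s,(t_{j,\alpha}))$ with $t_{j,\alpha}\equiv\alpha(s)$ modulo $T_{j-1}$. Let $E$ be a minimal subobject of $E'$ that maps onto $S$.

Every proper subobject of $E$ maps to zero in $S$, so $E$ is local with top $S$. Every map $E\to T_j/T_{j-1}$ factors through some $\alpha$, and so lifts to $T_j$. Hence $|\Hom(E,T)|=q_S^{[T:S]}$.
\end{proof}

Let $P$ be the direct sum of these objects $E$, one for each $S$. It is a projective generator of $\T(T)$. So $\Lambda=\Lambda(T):=\End P$ is a finite ring, and $h=\Hom(P,-)$ is an equivalence from $\T(T)$ to the finite right $\Lambda$-modules.

Define the finite $\Lambda$-module $\X_N=\Hom(P,V)$. For $Y\in\T(T)$, the natural map
\begin{equation}\label{eq:rep}
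\Hom(Y,V)\longrightarrow\Hom_\Lambda(hY,\X_N)
\end{equation}
is an isomorphism, since both sides are left exact in $Y$ and it is one for $Y=P$.

\section{Moments of random representations}\label{sec:mom}

From now on $X$ satisfies (a) and (b) of Section \ref{ass}.

\subsection{Random linear combinations}
We begin with a standard Fourier estimate; compare \cite{Wo}.

\begin{lem}\label{lem:fourier}
There is a constant $0<\kappa<1$, depending only on $\OO$ and $\varepsilon$, with the following property. Let $z_1,\dots,z_n$ be elements of a finite $\OO$-module $H$ such that every proper submodule omits at least $m$ of them. Let $\xi_1,\dots,\xi_n\in\OO$ be independent and satisfy {\rm(b)}. Then for all $z\in H$,
\[
\Big|\,\PP\Big(\sum_l\xi_lz_l=z\Big)-\frac1{|H|}\,\Big|\le\kappa^m.
\]
\end{lem}

\begin{proof}
Let $\psi$ be a nontrivial additive character of $\OO$, and let $\xi_l'$ be an independent copy of $\xi_l$. By (b),
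\[
|\EE\,\psi(\xi_l)|^2=\EE\,\mathrm{Re}\,\psi(\xi_l-\xi_l')\le1-\varepsilon\big(1-\cos(2\pi/|\OO|)\big).
\]
Choose $\kappa$ so that $\kappa^2$ bounds the right side.

If $\psi$ is a nontrivial character of $H$, then $\{z\mid\psi(\OO z)=1\}$ is a proper submodule. Hence $\prod_l|\EE\,\psi(\xi_lz_l)|\le\kappa^m$, and Fourier inversion gives the result.
\end{proof}

\subsection{Injective solutions}
Let $I(\Gamma)$ be the number of $R$-homomorphisms $M(\Gamma)\to V$ that are injective on $W$. The division into types below follows Wood's use of codes and depth \cite{Wo}. The additional point is that a vector with small support may be sent by $X_i$ to a vector with large support. So the choices of vectors and the probabilities must be estimated together.

\begin{prop}\label{prop:inj}
For $M=M(\Gamma)$, we have $\EE\,I(\Gamma)=e^{N\chi(M)}+O\big(e^{N(\rho(M)-c)}\big)$.
\end{prop}

\begin{proof}
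We may assume $W\neq0$. A homomorphism $M\to V$ is a tuple $y=(y_1,\dots,y_N)\in(W^*)^N$ such that, for all $i$ and $j$,
\begin{equation}\label{eq:row}
\sum_lX_i(j,l)\,y_l(d)=y_j(\varphi_i(d))\qquad(d\in D_i).
\end{equation}
For fixed $y$, these $rN$ conditions involve different rows and are independent.

Put $L=\log_2|W|$, and let $0<\delta<1/(2L)$. For a submodule $K\subset W$, put $H=(W/K)^*$. Say that $y$ has {\em type} $K$ if
\begin{itemize}
\item the set $J=\{l\mid y_l\notin H\}$ has at most $L\delta N$ elements, and
\item for each proper submodule $H'\subset H$, at least $\delta N$ of the $y_l$ lie in $H\setminus H'$.
\end{itemize}
Every $y$ has some type. Indeed, start from $H=W^*$, and replace $H$ by $H'$ whenever $H'$ violates the second condition. This stops after at most $L$ steps.

There are at most $e^{\eta N}$ choices for $J$ and $(y_l)_{l\in J}$, where $\eta\to0$ as $\delta\to0$. Fix $\delta$ so that $4\eta\le\min\{\log2,-\log(1-\varepsilon)\}$.

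\smallskip
{\em Type zero.} All but $O(e^{\eta N}(|W|/2)^N)$ tuples have type $0$. Such a tuple generates $W^*$, so it is injective on $W$. The restriction $W^*\to D_i^*$ is onto. By Lemma \ref{lem:fourier}, each condition \eqref{eq:row} therefore has probability $|D_i|^{-1}(1+O(\kappa^{\delta N}))$. These tuples contribute $e^{N\chi(M)}(1+O(e^{-cN}))$.

\smallskip
{\em Type $K\ne0$.} Put $E_i=D_i\cap K$ and $K'=K+\sum_i\varphi_i(E_i)$. Let $Z$ be the kernel of the surjection
\[
\bigoplus_iE_i\longrightarrow K'/K,\qquad(e_i)\longmapsto\sum_i\varphi_i(e_i).
\]
Fix $J$ and $(y_l)_{l\in J}$. As we count only injective $y$, we may assume that no nonzero element of $K$ is killed by all the $y_l$ with $l\in J$.

Condition on the columns of the $X_i$ indexed by $J$. For $j\notin J$, the functional $y_j$ vanishes on $K$, and \eqref{eq:row} gives
\begin{equation}\label{eq:small}
y_j(\varphi_i(e))=\sum_{l\in J}X_i(j,l)\,y_l(e)\qquad(e\in E_i).
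\end{equation}
This determines $y_j$ on $K'$, leaving at most $|W/K'|$ choices for $y_j$. There is no choice at all unless
\begin{equation}\label{eq:obst}
\sum_i\sum_{l\in J}X_i(j,l)\,y_l(e_i)=0\qquad\text{for all }(e_i)\in Z.
\end{equation}
If $Z\ne0$, take a nonzero $(e_i)\in Z$. Some coefficient $y_l(e_i)$ is nonzero, so \eqref{eq:obst} has probability at most $1-\varepsilon$ by (b). These events are independent for the $N-|J|\ge N/2$ indices $j\notin J$.

Now take any $y$ of type $K$ that satisfies \eqref{eq:small}, and expose the remaining columns. The restriction $H\to(D_i/E_i)^*$ is onto. By Lemma \ref{lem:fourier}, each condition \eqref{eq:row} has conditional probability at most $|D_i/E_i|^{-1}(1+|W|\kappa^{\delta N})$.

Put $\theta=\log|K'|-\sum_i\log|E_i|$, so that $\log|W/K'|-\sum_i\log|D_i/E_i|=\chi(M)-\theta$. The expected number of injective solutions of type $K$ is then
\[
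O\big(e^{\eta N}e^{N(\chi(M)-\theta)}(1-\varepsilon)^{N/2}\big)\ \text{ if }Z\ne0,\qquad
O\big(e^{\eta N}e^{N(\chi(M)-\theta)}\big)\ \text{ if }Z=0.
\]
In the first case, $\chi(M)-\theta\le\rho(M)$ by Lemma \ref{lem:compare}(ii). In the second, $\theta=\log|K|\ge\log2$, and $\chi(M)\le\rho(M)$. By the choice of $\delta$, both bounds are $O(e^{N(\rho(M)-c)})$.
\end{proof}

\subsection{The moment formula}
We can now compute the first moment for every module. Higher and mixed moments are included, as one may take direct sums.

\begin{thm}\label{thm:moment}
For every $M\in\R$,
\[
\EE\,|\Hom(M,V)|=e^{N\rho(M)}\big(\nu(M)+O(e^{-cN})\big).
\]
\end{thm}

\begin{proof}
Write $M=M(\Gamma)$, and sort the homomorphisms by the intersection of their kernel with $W$. By \eqref{eq:closed}, $|\Hom(M,V)|=\sum_KI(\Gamma/K)$, the sum being over closed $K$. Since $\rho(M/RK)\le\rho(M)$, Proposition \ref{prop:inj} shows that the expectation is
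\[
\sum_Ke^{N\chi(M/RK)}+O\big(e^{N(\rho(M)-c)}\big).
\]
The modules $RK$ are distinct, and they include all the optimal submodules.
\end{proof}

\begin{cor}\label{cor:reduce}
With probability $1-O(e^{-cN})$, we have $|\Hom(M,V)|=e^{N\rho(M)}\,|\Hom(M^\sst,V)|$.
\end{cor}

\begin{proof}
The definitions of $M^\pm$ give $\rho(M^-)=0$, $\rho(M/M^+)=\chi(M/M^+)=\rho(M)$, and $\nu(M^-)=\nu(M/M^+)=1$. By Theorem \ref{thm:moment} and Lemma \ref{lem:euler}, the positive integers $|\Hom(M^-,V)|$ and $|\Ext^1(M/M^+,V)|$ have expectation $1+O(e^{-cN})$. So both groups vanish with the stated probability.

In that case $\Hom(M,V)=\Hom(M/M^-,V)$. This group is an extension of $\Hom(M^\sst,V)$ by $\Hom(M/M^+,V)$, and the latter has order $e^{N\rho(M)}$.
\end{proof}

\section{Convergence via Hall numbers}\label{sec:conv}

\subsection{Inversion of moments}
Let $\Lambda$ be a finite ring. All $\Lambda$-modules below are finite. Write $a_B=|\Aut B|$, and let $\inj(B,C)$ be the number of injective maps $B\to C$. The {\em Hall number} $g^C_{A,B}$ counts the submodules of $C$ isomorphic to $B$ with quotient isomorphic to $A$. We use C. Riedtmann's formula \cite{Ri},
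\begin{equation}\label{eq:ried}
g^C_{A,B}=\frac{|\Ext^1_\Lambda(A,B)_C|}{|\Hom_\Lambda(A,B)|}\cdot\frac{a_C}{a_Aa_B},
\end{equation}
where the subscript $C$ selects the extensions with middle term isomorphic to $C$.

The following proposition is the dual form of a case of the moment problem solved by W. Sawin and Wood \cite{SW}. We include a proof.

\begin{prop}\label{prop:invert}
Let $\X_N$ be random $\Lambda$-modules with $\EE\inj(C,\X_N)\to1$ for every $C$. Then $\mu_\Lambda$, defined by \eqref{eq:mu}, is a probability measure, and $\PP(\X_N\cong B)\to\mu_\Lambda(B)$ for every $B$.
\end{prop}

\begin{proof}
Fix $B$, and put $z_S=|\Ext^1_\Lambda(S,B)|/|\Hom_\Lambda(S,B)|$ and $q_S=|\End S|$. For an injection $\iota\colon B\to\X_N$, let $d_S(\iota)$ be the multiplicity of $S$ in the socle of $\X_N/\iota B$. Then
\begin{equation}\label{eq:indicator}
a_B\,\mathbf 1[\X_N\cong B]=\sum_\iota\prod_S\mathbf 1[d_S(\iota)=0].
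\end{equation}

For a tuple $e=(e_S)$ of nonnegative integers, put $A_e=\bigoplus_SS^{e_S}$. Count the pairs consisting of $\iota$ and a submodule of $\X_N/\iota B$ isomorphic to $A_e$. In terms of Gaussian binomial coefficients, this gives
\[
\sum_\iota\prod_S\binom{d_S(\iota)}{e_S}_{q_S}=\sum_C\frac{a_B\,g^C_{A_e,B}}{a_C}\,\inj(C,\X_N).
\]
The right side is a finite sum. By \eqref{eq:ried}, its expectation tends to $\prod_Sz_S^{e_S}/|\mathrm{GL}_{e_S}(\FF_{q_S})|$. Put
\[
b_{S,k}(d)=q_S^{k(k-1)/2}\binom dk_{q_S},\qquad \beta_{S,k}=\frac{z_S^k}{(q_S-1)(q_S^2-1)\cdots(q_S^k-1)}.
\]
We have shown that
\begin{equation}\label{eq:mixed}
\EE\sum_\iota\prod_Sb_{S,e_S}(d_S(\iota))\longrightarrow\prod_S\beta_{S,e_S}.
\end{equation}

For $d\ge1$, Pascal's rule gives $b_{S,k}(d)=u_{k-1}+u_k$, where $u_{-1}=0$ and $u_k=q_S^{k(k+1)/2}\binom{d-1}k_{q_S}$. The alternating sums of the $b_{S,k}(d)$ therefore telescope, and for all $d,t\ge0$,
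\[
\Big|\,\mathbf 1[d=0]-\sum_{k\le t}(-1)^kb_{S,k}(d)\Big|\le b_{S,t+1}(d).
\]
Replace each indicator on the right of \eqref{eq:indicator} by this partial sum. The error for a given $\iota$ is at most
\[
\sum_Sb_{S,t+1}(d_S(\iota))\prod_{S'\ne S}\ \sum_{k\le t}b_{S',k}(d_{S'}(\iota)).
\]
Sum over $\iota$, take expectations, and let $N\to\infty$ using \eqref{eq:mixed}. Since $\sum_k\beta_{S,k}<\infty$, the resulting error tends to zero as $t\to\infty$. By Euler's identity,
\[
a_B\,\PP(\X_N\cong B)\longrightarrow\prod_S\sum_{k\ge0}(-1)^k\beta_{S,k}=\prod_S\prod_{j\ge1}(1-z_Sq_S^{-j}).
\]

Finally, $|\X_N|=\sum_{I}\inj(\Lambda/I,\X_N)$, the sum being over the right ideals $I$, so $\EE|\X_N|$ is bounded for large $N$. There are finitely many modules of each order. Hence the sequence is tight and the limit has mass one.
\end{proof}

\subsection{The general limit theorem}

\begin{thm}\label{thm:limit}
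Let $M_1,\dots,M_s\in\R$, and put $T=\bigoplus_jM_j^\sst$ and $\Lambda=\Lambda(T)$. Then $\X_N$ converges in distribution to a random $\Lambda$-module $\X$ with law $\mu_\Lambda$. Consequently,
\[
\big(e^{-N\rho(M_j)}|\Hom(M_j,V)|\big)_j\longrightarrow\big(|\Hom_\Lambda(hM_j^\sst,\X)|\big)_j
\]
in distribution. If the $M_j$ are semistable, then the $\OO$-modules $\Hom(M_j,V)$ converge jointly to the $\Hom_\Lambda(hM_j,\X)$.
\end{thm}

\begin{proof}
Let $C=hY$ be a finite $\Lambda$-module. By \eqref{eq:rep} and Theorem \ref{thm:moment}, $\EE|\Hom_\Lambda(C,\X_N)|$ tends to $\nu(Y)$, which is the number of submodules of $C$. On the other hand,
\[
|\Hom_\Lambda(C,\X_N)|=\sum_{C'\subset C}\inj(C/C',\X_N).
\]
Induction on $|C|$ gives $\EE\inj(C,\X_N)\to1$, so Proposition \ref{prop:invert} applies. The remaining claims follow from \eqref{eq:rep} and Corollary \ref{cor:reduce}.
\end{proof}

\begin{cor}\label{cor:indep}
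\begin{enumerate}[(i)]
\item For $T\in\T$, the probability that $\Hom(T,V)=0$ tends to $\prod_S\prod_{j\ge1}(1-q_S^{-j})$, where $S$ runs over the isomorphism classes of composition factors of $T$.
\item If no two of $T_1,\dots,T_s\in\T$ share a composition factor, then the $\Hom(T_j,V)$ are asymptotically independent.
\end{enumerate}
\end{cor}

\begin{proof}
(i) On $\T$, the groups $\Hom(-,V)$ and $\Ext^1(-,V)$ have equal orders. The first is left exact and the second is right exact, by Lemma \ref{lem:euler}. So if they vanish on $T$, they vanish on all of $\T(T)$. Thus $\Hom(T,V)=0$ if and only if $\X_N=0$, and the limit is $\mu_\Lambda(0)$.

(ii) A subobject of $\bigoplus_jT_j^m$ is the direct sum of its projections, as one sees by comparing composition factors. Hence $\T(\bigoplus_j T_j)$ is the product of the $\T(T_j)$, and \eqref{eq:mu} is a product measure.
\end{proof}

\section{Cokernels of polynomials}\label{sec:cok}

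In this section the $X_i$ are integer matrices with independent entries. They are {\em balanced at} $p$ if there is an $\varepsilon>0$, independent of $N$, such that each entry lies in each class modulo $p$ with probability at most $1-\varepsilon$. We take $\OO=\ZZ/a$, with the $X_i$ balanced at every prime dividing $a$. Write $R_b=(\ZZ/b)\langle x_1,\dots,x_r\rangle$. For $b\mid a$, the function $\chi$ and the notion of semistability for an $R_b$-module are the same over $R_b$ and over $R_a$.

\subsection{Inner rank}
Let $A$ be an $m\times n$ matrix over $\ZZ\langle x_1,\dots,x_r\rangle$, so that $A(X)$ is an integer matrix of size $mN\times nN$. For $b\mid a$, put $M_{A,b}=R_b^n/R_b^mA$. Then $\Hom(M_{A,b},V)$ is isomorphic to the kernel of $A(X)$ modulo $b$. The Smith normal form gives
\begin{equation}\label{eq:smith}
|\cok A(X)\otimes\ZZ/b|=b^{N(m-n)}\,|\Hom(M_{A,b},V)|.
\end{equation}
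When $m=n$, the two groups in \eqref{eq:smith} are isomorphic.

The {\em inner rank} of $A$ over a field $k$ is the least $t$ such that $A=BC$, where $B$ and $C$ are matrices over $k\langle x_1,\dots,x_r\rangle$ of sizes $m\times t$ and $t\times n$. A square matrix is {\em full} if its inner rank equals its size. Every nonzero polynomial is a full $1\times1$ matrix. We use Cohn's theorem that submodules of free $k\langle x_1,\dots,x_r\rangle$-modules are free, of well-defined rank \cite[Ch.~2]{Co}.

\begin{lem}\label{lem:full}
If $A$ has inner rank $t$ over $\FF_p$, then $\rho(M_{A,p})=(n-t)\log p$. If $A$ is square and full over $\FF_p$ for every prime $p\mid a$, then $A$ acts injectively on $R_b^n$ and $M_{A,b}\in\T$, for all $b\mid a$.
\end{lem}

\begin{proof}
The finitely presented quotients of $M_{A,p}$ are the modules $R_p^n/L$, where $L$ is free of finite rank and contains the rows of $A$. Such a quotient has $\chi=(n-\rank L)\log p$. A basis of $L$ gives a factorization $A=BC$ of inner size $\rank L$. Conversely, in a factorization of inner size $t$, the rows of $C$ span such an $L$ of rank at most $t$. This proves the first claim.

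If $A$ is full over $\FF_p$, its $n$ rows span a free module of rank $n$. So $A$ is injective on $R_p^n$, and $\chi(M_{A,p})=\rho(M_{A,p})=0$. For $bp\mid a$, apply $A$ to the sequence $0\to R_p^n\to R_{bp}^n\to R_b^n\to0$. By induction on $b$ and the snake lemma, $A$ is injective on $R^n_{bp}$, and
\begin{equation}\label{eq:filt}
0\longrightarrow M_{A,p}\longrightarrow M_{A,bp}\longrightarrow M_{A,b}\longrightarrow0
\end{equation}
is exact. Now use Proposition \ref{prop:T}.
\end{proof}

\subsection{Exponents}
To pass from $\ZZ/p^k$ to $\ZZ_p$, we must show that no mass escapes. The compactness argument below is in the spirit of J. Tate's arguments for $p$-divisible groups \cite{Ta}.

\begin{prop}\label{prop:tight}
Let $A$ be square and full over $\FF_p$, and let the $X_i$ be balanced at $p$. Then
\[
\lim_{k\to\infty}\ \limsup_{N\to\infty}\ \PP\big(p^{k-1}(\cok A(X)\otimes\ZZ_p)\ne0\big)=0.
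\]
\end{prop}

\begin{proof}
In this proof put $V=(\QQ_p/\ZZ_p)^N$. For a module killed by $p^k$, this does not change $\Hom(-,V)$. Write $G[p^k]$ for the $p^k$-torsion of $G$.

Let $\mathcal D$ be the class of $p$-power torsion $\ZZ\langle x_1,\dots,x_r\rangle$-modules $G$ with $pG=G$ and with every $G[p^k]$ semistable. For $G\in\mathcal D$, let $\mathcal E_k(G)$ be the event that $\Hom(G[p^k],V)$ has an element of order $p^k$. For $j\le k$ we have $G[p^k]/p^jG[p^k]\cong G[p^j]$. So $\Hom(G[p^j],V)$ is the $p^j$-torsion of $\Hom(G[p^k],V)$, and the events $\mathcal E_k(G)$ decrease with $k$.

Let $G_A$ be the cokernel of $A$ on $(\QQ_p/\ZZ_p)\langle x_1,\dots,x_r\rangle^n$. Lemma \ref{lem:full} and the snake lemma give $G_A[p^k]=M_{A,p^k}$. Thus $G_A\in\mathcal D$, and $\mathcal E_k(G_A)$ is the event in the statement. We prove that $\lim_k\limsup_N\PP(\mathcal E_k(G))=0$ for all $G\in\mathcal D$, by induction on the length of $G[p]$ in $\T$. The case $G=0$ is trivial.

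Suppose first that $G$ has a proper nonzero submodule $G'\in\mathcal D$. Since $G'$ is divisible, the sequences
\[
0\to G'[p^k]\to G[p^k]\to(G/G')[p^k]\to0
\]
are exact, and so $G/G'\in\mathcal D$. If neither $\mathcal E_k(G')$ nor $\mathcal E_k(G/G')$ occurs, then $\Hom(G[p^{2k}],V)$ is killed by $p^{2k-2}$. Hence $\mathcal E_{2k}(G)\subset\mathcal E_k(G')\cup\mathcal E_k(G/G')$, and induction applies.

Suppose now that there is no such $G'$. Let $\mathcal U_k$ be the finite set of subobjects of $G[p^k]$ that do not contain $G[p]$. We claim that $|\mathcal U_k|$ is bounded.

If not, the members of $\bigcup_k\mathcal U_k$ have unbounded exponents. By K\"onig's lemma, there is a submodule $U\subset G$ such that $U[p^k]$ lies in $\mathcal U_k$ and has exponent $p^k$, for every $k$. For fixed $k$, the subobjects $(p^jU)[p^k]=p^j(U[p^{j+k}])$ of $G[p^k]$ are nonzero and decrease with $j$, so they stabilize. It follows that $G'=\bigcap_jp^jU$ is nonzero, divisible, and in $\mathcal D$. It does not contain $G[p]$, a contradiction.

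The elements of order $p^k$ in $\Hom(G[p^k],V)$ are the maps that do not vanish on $G[p]$. By Theorem \ref{thm:moment}, their expected number tends to $\nu(G[p^k])-\nu(G[p^k]/G[p])=|\mathcal U_k|$. If there is one such map, there are at least $p^k-p^{k-1}$. Hence $\limsup_N\PP(\mathcal E_k(G))\le|\mathcal U_k|/(p^k-p^{k-1})$, which tends to zero.
\end{proof}

\subsection{The limit law of the cokernel}
The answer to the question in the introduction is the following theorem.

\begin{thm}\label{thm:main}
Let $A_1,\dots,A_s$ be matrices over $\ZZ\langle x_1,\dots,x_r\rangle$, with $A_j$ of size $m_j\times n_j$. Let $X_1,\dots,X_r$ have independent entries and be balanced at every prime dividing $a$. Put
\[
\Lambda=\Lambda\Big(\bigoplus_{j}\bigoplus_{b\mid a}M_{A_j,b}^\sst\Big),\qquad
\gamma_{j,b}=(m_j-n_j)\log b+\rho(M_{A_j,b}),
\]
and let $\X$ have law $\mu_\Lambda$. The following hold as $N\to\infty$.
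\begin{enumerate}[(i)]
\item Jointly in distribution, for all $j$ and all $b\mid a$,
\[
e^{-\gamma_{j,b}N}\,|\cok A_j(X)\otimes\ZZ/b|\longrightarrow|\Hom_\Lambda(hM_{A_j,b}^\sst,\X)|.
\]
\item If each $A_j$ is square and full over $\FF_p$ for all $p\mid a$, then jointly in distribution
\[
\cok A_j(X)\otimes\ZZ/a\longrightarrow\Hom_\Lambda(hM_{A_j,a},\X).
\]
\item Under the hypothesis of {\rm(ii)}, the groups $\cok A_j(X)\otimes\ZZ_p$, for all $j$ and all $p\mid a$, converge jointly in distribution to finite groups.
\end{enumerate}
None of the limits depends on the laws of the entries.
\end{thm}

\begin{proof}
Part (i) is Theorem \ref{thm:limit} together with \eqref{eq:smith}. Part (ii) follows in the same way, since the modules are semistable by Lemma \ref{lem:full}.

For (iii), apply (ii) with $a^k$ in place of $a$. A finitely generated $\ZZ_p$-module is isomorphic to a given group $B$ killed by $p^{k-1}$ if and only if its reduction modulo $p^k$ is. So the probability of each tuple of finite groups converges. The limits sum to one by Proposition \ref{prop:tight}.
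\end{proof}

The orders in (i) determine the groups $\cok A_j(X)\otimes\ZZ/a$, so (i) describes these groups for arbitrary $A_j$. The hypothesis of (ii) is necessary for a square matrix: if $A$ is not full over $\FF_p$, then $\cok A(X)\otimes\FF_p$ has dimension at least $N$.

\subsection{Irreducible polynomials}
A polynomial in $R_p$ is {\em irreducible} if it is not constant and is not a product of two nonconstant polynomials.

\begin{cor}\label{cor:CL}
Let $f\in\ZZ\langle x_1,\dots,x_r\rangle$ be congruent modulo $p$ to a product $f_1\cdots f_m$ of irreducible polynomials, with $m\ge1$. Let the $X_i$ be balanced at $p$.
\begin{enumerate}[(i)]
\item The probability that $p\nmid\det f(X)$ tends to $\prod_S\prod_{j\ge1}(1-|\End S|^{-j})$, where $S$ runs over the isomorphism classes of the modules $R_p/R_pf_i$.
\item The limit law of $\cok f(X)\otimes\ZZ_p$ is the Cohen--Lenstra measure if and only if $m=1$ and $\End(R_p/R_pf)=\FF_p$.
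\end{enumerate}
\end{cor}

\begin{proof}
(i) The subobjects of $R_p/R_pg$ correspond to the left ideals of rank one containing $g$, that is, to the right factors of $g$. So the modules $R_p/R_pf_i$ are simple in $\T$. They are the successive quotients of the chain of ideals $R_pf_i\cdots f_m$. Apply Corollary \ref{cor:indep}(i).

(ii) Suppose $S=M_{f,p}$ is simple with $q_S=p$, and put $T=M_{f,p^k}$. By \eqref{eq:filt}, $[T:S]=k$ and $p^{k-1}T\ne0$, so $|\End T|\ge p^k$. Every simple quotient of $T$ is a quotient of $T/pT=S$, so $T$ is local. By Lemma \ref{lem:proj}, we may take $P=T$, and then $\Lambda=\ZZ/p^k$ and $\X_N\cong\cok f(X)\otimes\ZZ/p^k$.

If $p^{k-1}B=0$, then $\Ext^1_\Lambda(\ZZ/p,B)=B/pB$ has the same order as $\Hom_\Lambda(\ZZ/p,B)$. So $\mu_\Lambda(B)$ is the Cohen--Lenstra mass of $B$.

Conversely, the second moment of $|\Hom(M_{f,p},V)|$ is bounded by Theorem \ref{thm:moment}, so its limit law has mean $\nu(M_{f,p})$. For the Cohen--Lenstra measure this mean is $2$, by the case $f=x_1$. Hence $M_{f,p}$ is simple, and (i) forces $q_S=p$.
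\end{proof}

\begin{example}
Let $f,g\in R_p$ be homogeneous and irreducible. A map $R_p/R_pf\to R_p/R_pg$ is a sum of homogeneous maps. A homogeneous map of positive degree is not onto, so it is zero by simplicity. Hence $\End(R_p/R_pf)=\FF_p$, and the two modules are isomorphic only if $f$ and $g$ are proportional.

A homogeneous quadratic polynomial is irreducible if its coefficient matrix has rank at least two. For odd $p$, Corollaries \ref{cor:CL} and \ref{cor:indep}(ii) therefore show that the $p$-parts of the cokernels of
\[
X_1,\qquad X_2,\qquad X_1X_2-X_2X_1,\qquad X_1X_2+X_2X_1,\qquad X_1^2+X_2^2
\]
converge to five independent Cohen--Lenstra groups.
\end{example}

\subsection{Rank over the rationals}
We need one more fact, which goes back to S. Amitsur \cite{Am} and Cohn \cite{Co}. If $A$ has inner rank $t$ over $\QQ$, then for some $n_0\ge1$ there is a tuple $Y$ of rational $n_0\times n_0$ matrices with $\rank A(Y)=tn_0$.

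\begin{cor}\label{cor:rank}
Let all entries of $X_1,\dots,X_r$ be independent copies of one nonconstant integer-valued random variable. If $A$ has inner rank $t$ over $\QQ$, then $\rank_\QQ A(X)=tN$ with probability tending to one. In particular, $\PP(\det f(X)=0)\to0$ for every nonzero polynomial $f$.
\end{cor}

\begin{proof}
A factorization of $A$ gives $\rank_\QQ A(X)\le tN$. For the other inequality, let $p$ be a large prime. Then the $X_i$ are balanced at $p$. Also $Y$ can be reduced modulo $p$ without lowering the rank of $A(Y)$, so $A$ has inner rank at least $t$ over $\FF_p$.

Put $M=M_{A,p}$. By Lemma \ref{lem:full} and Corollary \ref{cor:reduce}, with probability tending to one,
\[
\rank_\QQ A(X)\ge\rank_{\FF_p}A(X)\ge tN-\dim_{\FF_p}\Hom(M^\sst,V).
\]
Let $A$ have $n$ columns and entries of degree at most $d$. The proof of Lemma \ref{lem:exist} gives $M=M(\Gamma)$ with $\dim W\le L:=n(1+r+\dots+r^d)$. Optimal submodules are generated by their intersections with $W$, so $M^\sst$ has length at most $L$. Corollary \ref{cor:indep}(i) now gives
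\[
\liminf_{N\to\infty}\ \PP\big(\rank_\QQ A(X)=tN\big)\ge\prod_{j\ge1}(1-p^{-j})^L.
\]
Since $L$ does not depend on $p$, we conclude by letting $p\to\infty$.
\end{proof}

\end{document}
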